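\documentclass[10pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs,framed}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bigO}{\mathcal{O}}
\newcommand{\dd}{\mathinner{.\,.}}
\newcommand{\SA}{\mathrm{SA}}
\newcommand{\ISA}{\mathrm{SA}^{-1}}
\newcommand{\LCP}{\mathrm{LCP}}
\newcommand{\LCE}{\mathrm{LCE}}
\newcommand{\BWT}{\mathrm{BWT}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\anc}{\mathrm{anc}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\cnt}{\mathrm{d}}
\newcommand{\Walks}{\mathcal{Q}}
\newcommand{\Texts}{\mathcal{T}(n,\sigma,\delta)}
\newcommand{\opt}{\lceil\log_\tau\mu\rceil}
\newcommand{\zero}{\mathtt{0}}
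\newcommand{\one}{\mathtt{1}}

\title{Logarithmic Lower Bounds for Central String Queries\\ in Optimal Compressed Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A text of length $n$, alphabet size $\sigma$, and substring complexity $\delta$ can be stored in $\bigO(\delta\log\mu)$ words, where $\mu=\max(2,\frac{n\log\sigma}{\delta\log n})$, and this is optimal. Kempa and Kociumaka (SODA 2026) proved that suffix array (SA), inverse suffix array, LCP array, and longest common extension (LCE) queries need $\Omega(\log n/\log\log n)$ time in $\delta\log^{\bigO(1)}n$ space. No stronger bound was known in the optimal space, even for random access. We consider every space budget $\bigO(\tau\cdot\delta\log\mu)$ with $\tau\ge2$.
\begin{itemize}
\item Each of these five queries needs $\Omega(\log_\tau\mu)$ time in the cell-probe model, for all $n$, $\sigma$, $\tau$, and all $\delta$ above an absolute constant. In the optimal space, the bound is $\Omega(\log n)$ whenever $\delta\le n^{1-\Omega(1)}$.
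\item The bound is tight in the whole range for random access and, by a new data structure, for LCE queries. For the other three queries, it is tight when $\tau\ge\log^{2+\epsilon}n$.
\end{itemize}
The same proof shows that random access to a string given by a grammar of size $g=n^{1-\epsilon}$, for any constant $\epsilon\in(0,1)$, needs $\Omega(\log n)$ time in $\bigO(g)$ space. Thus, the data structure of Bille et al.\ is optimal, which answers a long-standing question.
\end{abstract}

\begin{table}[h]
\centering
\begin{tabular}{lclll}
\toprule
\textbf{Query} & \textbf{Lower Bound} & \textbf{Proof} & \textbf{Tight for} & \textbf{Upper Bound}\\
\midrule
Random access & $\Omega(\opt)$ & Section~\ref{sec:ra} & all $\tau\ge2$ & \cite{BCG21,KNP23}\\
$\LCE$ & $\Omega(\opt)$ & Section~\ref{sec:lce} & all $\tau\ge2$ & Section~\ref{sec:lce-upper}\\
$\ISA$ & $\Omega(\opt)$ & Section~\ref{sec:isa} & $\tau\ge\log^{2+\epsilon}n$ & \cite{GNP20,KK20}, Section~\ref{sec:sa-upper}\\
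$\SA$, $\LCP$ & $\Omega(\opt)$ & Section~\ref{sec:sa} & $\tau\ge\log^{2+\epsilon}n$ & \cite{GNP20,KK20}, Section~\ref{sec:sa-upper}\\
\bottomrule
\end{tabular}
\caption{Query time in $\bigO(\tau\cdot\delta\log\mu)$ words. The lower bounds hold for every $\tau\ge2$ and every alphabet size.}
\end{table}

\section{Introduction}\label{sec:intro}

A compressed index answers queries about a text in space close to the compressed size of the text. The standard yardstick for this size is the substring complexity $\delta(T)$. For $2\le\sigma\le n$ and $1\le\delta\le n$, let $\Texts$ be the set of texts $T\in[0\dd\sigma)^n$ with $\delta(T)\le\delta$, and let
\[
\mu=\max\Big(2,\ \frac{n\log\sigma}{\delta\log n}\Big).
\]
Kociumaka, Navarro, and Prezza~\cite{KNP23} showed that $\bigO(\delta\log\mu)$ words suffice to store such a text, and that this bound cannot be improved. We call it the \emph{optimal space}. The following \emph{upper bounds} are known.
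\begin{itemize}
\item Block trees give random access in $\bigO(\log\mu)$ time in the optimal space, and in $\bigO(\opt)$ time in $\tau$ times more space~\cite{BCG21,KNP23}. For a grammar of size $g$, $\bigO(\log n)$ time is possible in $\bigO(g)$ space~\cite{BLR15}.
\item LCE queries take $\bigO(\log n)$ time in the optimal space~\cite{KK23}, and $\bigO(\frac{\log n}{\log\log n})$ time in $\bigO(\delta\log^{4+\epsilon}n)$ space~\cite{KK26}.
\item $\SA$ and $\ISA$ queries take $\bigO(\log^{4+\epsilon}n)$ time in the optimal space~\cite{KK23}. These queries and LCP array queries take $\bigO(\frac{\log n}{\log\log n})$ time in $\delta\log^{\bigO(1)}n$ space~\cite{GNP20,KK20,KK26}.
\end{itemize}

The known \emph{lower bounds} stop at $\Omega(\frac{\log n}{\log\log n})$. Verbin and Yu~\cite{VY13} proved this bound for random access in $\delta\log^{\bigO(1)}n$ space. Kempa and Kociumaka~\cite{KK26} proved it for SA, $\ISA$, LCP, and LCE queries, and they proposed the fastest query time in the optimal space as a target for future work. Duyster and Kociumaka~\cite{DK26} then determined the complexity of random access when $\tau\ge\log^{\epsilon}n$ and $\delta\ge\log^{2+\epsilon}n$. They left three questions open, among others. Can random access take $o(\log n)$ time in $\bigO(g)$ space for some $g\le n^{1-\Omega(1)}$? Do the lower bounds of~\cite{KK26} extend to other parameter regimes? Do LCE queries admit the trade-off of block trees? This paper addresses all three through a single question:
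\begin{center}
\emph{How fast can string queries be in the optimal space, and how much time does extra space save?}
\end{center}

\paragraph{Our Results}
Our main result is a lower bound for all five queries that reaches down to the optimal space.

\begin{theorem}\label{th:lower}
There is an absolute constant $\delta_0$ such that the following holds for all $2\le\sigma\le n$, $\delta_0\le\delta\le n$, and $\tau\ge2$. Every data structure that uses $\bigO(\tau\cdot\delta\log\mu)$ words for each $T\in\Texts$ and answers any one of
\begin{itemize}
\item random access queries (Section~\ref{sec:ra}),
\item inverse suffix array queries (Section~\ref{sec:isa}),
\item LCE queries (Section~\ref{sec:lce}),
\item suffix array queries or LCP array queries (Section~\ref{sec:sa})
\end{itemize}
has query time $\Omega(\opt)$. The bound holds in the cell-probe model. It also holds for bounded-error randomized data structures, where for LCE queries we require $\sigma=2$.
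\end{theorem}

Setting $\sigma=2$, $\delta=\sqrt n$, and $\tau=\log^{\bigO(1)}n$ recovers \cite[Theorem~1.1]{KK26}. Setting $\tau=2$ instead raises that bound to $\Omega(\log n)$. Randomization does help LCE queries over large alphabets (Remark~\ref{rm:hash}), so the last restriction cannot be dropped.

\begin{theorem}\label{th:upper}
Let $2\le\sigma\le n$, $1\le\delta\le n$, and $\tau\ge2$. For each $T\in\Texts$, there is a deterministic data structure of $\bigO(\tau\delta\opt)=\bigO(\tau\cdot\delta\log\mu)$ words that answers random access and LCE queries in $\bigO(\opt)$ time. If $\tau\ge\log^{2+\epsilon}n$ for a constant $\epsilon>0$, the same bounds hold for SA, $\ISA$, and LCP array queries.
\end{theorem}

The new part of Theorem~\ref{th:upper} is the LCE data structure. The other parts are block trees and a $\tau$-ary version of the index of~\cite{GNP20}. Together, the two theorems determine the complexity of random access and LCE queries in the whole range. For example, if $\delta_0\le\delta\le n^{1-\Omega(1)}$, the best time in the optimal space is $\Theta(\log n)$, and the least space that allows $\bigO(\frac{\log n}{\log\log n})$ time is $\delta\log^{1+\Theta(1)}n$.

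\paragraph{Lower Bounds for Grammars}
Our hard texts have small grammars, which gives the following result.

\begin{corollary}\label{cr:grammar}
Let $2\le\sigma\le n$, $g\le n$, $\tau\ge2$, and $\mu_g=\max(2,\frac{n\log\sigma}{g\log n})$. Consider texts in $[0\dd\sigma)^n$ that are generated by a straight-line grammar of size at most $g$. If $g\ge n^{\epsilon}$ for a constant $\epsilon>0$, then random access in $\bigO(\tau g)$ words needs $\Omega(\lceil\log_\tau\mu_g\rceil)$ time. For run-length grammars, it suffices that $g\ge g_0\log n$, where $g_0$ is an absolute constant.
\end{corollary}

This matches the upper bound of~\cite{DK26}, whose lower bound requires $\tau\ge\log^{\Omega(1)}n$. In particular, $\Theta(\log n)$ is the optimal time in $\bigO(g)$ space for $n^{\Omega(1)}\le g\le n^{1-\Omega(1)}$.

\paragraph{What Remains Open}
For SA, $\ISA$, and LCP queries with $\tau\le\log^{2+o(1)}n$, we do not determine the complexity. In the optimal space, SA queries lie between $\Omega(\log n)$ and $\bigO(\log^{4+\epsilon}n)$. A higher lower bound would exceed the best one known for any explicit static problem~\cite{Sie04,Lar12,GGKS26}. On the other hand, Theorem~\ref{th:upper} cannot hold for SA queries with all parameters: in $\bigO(n)$ bits, deterministic SA queries on binary texts need $\Omega(\log\log n/\log\log\log n)$ time~\cite{KK26a}. Ordinary grammars of size $n^{o(1)}$ also remain open. We do not study construction time.

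\paragraph{Related Work}
The lower bounds of~\cite{VY13,DK26} also use layered grammars, but they rest on the communication complexity of lopsided set disjointness~\cite{Pat11}. That route does not distinguish $\tau=2$ from $\tau=\log n$. We use cell sampling~\cite{Sie04,PTW10} instead, with which Larsen~\cite{Lar12} obtained a logarithmic bound for polynomial evaluation. We combine it with the hitting property of expander walks~\cite{AKS87} and with an encoding argument in the style of Gennaro and Trevisan~\cite{GT00}. Storing information in the lengths of runs of zeros goes back to the space lower bound of~\cite{KNP23}. Our LCE structure combines block trees with a variant of minimizers~\cite{SWA03} and of the synchronizing-set LCE algorithm~\cite{KK19}. Recent results on suffix arrays in $\bigO(n\log\sigma)$ bits~\cite{Tha26,KK26a,KK26b} concern texts that need not be repetitive. We do not revisit the $\Theta(\log\log n)$ bounds of~\cite{KK26} for BWT, LF, and related queries.

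\paragraph{Organization of the Paper}
Section~\ref{sec:prelim} fixes the notation, and Section~\ref{sec:overview} outlines the proofs. Section~\ref{sec:walks} proves a lower bound for an auxiliary problem on walks, and Section~\ref{sec:texts} encodes this problem in texts. Section~\ref{sec:lower} proves Theorem~\ref{th:lower} and Corollary~\ref{cr:grammar}. Section~\ref{sec:upper} proves Theorem~\ref{th:upper}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic Definitions}

Logarithms are binary unless a base is given. Strings are indexed from $1$, and $\bigodot$ denotes concatenation. A \emph{random access} query returns $T[i]$. The value $\LCE_T(i,j)$ is the length of the longest common prefix of $T[i\dd n]$ and $T[j\dd n]$. The array $\SA_T$ lists the starting positions of the suffixes of $T$ in lexicographic order, and $\ISA_T$ is its inverse. We set $\LCP_T[1]=0$ and $\LCP_T[i]=\LCE_T(\SA_T[i-1],\SA_T[i])$ for $i>1$.

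Let $\cnt_\ell(X)$ be the number of distinct length-$\ell$ substrings of $X$. The \emph{substring complexity} of $X$ is $\delta(X)=\max_\ell\cnt_\ell(X)/\ell$. Fewer than $\ell$ fragments of length $\ell$ cross the junction of two strings, so
\begin{equation}\label{eq:concat}
\delta(XY)\le\delta(X)+\delta(Y)+1.
\end{equation}
A \emph{straight-line grammar} is an acyclic context-free grammar with one rule per nonterminal. Its size is the total length of the right-hand sides. In a \emph{run-length} grammar, a run of equal symbols counts as one symbol.

\subsection{Expanders and Rudin--Shapiro Strings}

For a permutation $\rho$, let $\mathbf P_\rho$ be its permutation matrix. Matrix norms are spectral norms.

\begin{theorem}[{\cite{GG81}; see \cite[Theorem~8.2]{HLW06}}]\label{th:expander}
There is an absolute constant $D\ge2$ such that, for every perfect square $W$, there are permutations $\rho_0,\dots,\rho_{D-1}$ of $[0\dd W)$ for which $\mathbf G=\frac1D\sum_a\mathbf P_{\rho_a}$ satisfies $\|\mathbf G-\mathbf J\|\le\frac18$. Here $\mathbf J$ is the matrix with all entries equal to $1/W$.
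\end{theorem}

The cited graphs are given by $8$ permutations and have $\|\mathbf G-\mathbf J\|\le5\sqrt2/8$. Their $20$-fold compositions give the statement above.

The \emph{Rudin--Shapiro strings}~\cite{Rud59} are defined by $P_0=Q_0=\zero$, $P_{k+1}=P_kQ_k$, and $Q_{k+1}=P_k\overline{Q_k}$, where the bar flips all bits.

\begin{lemma}\label{lm:rs}
The string $P_k$ has length $2^k$, a grammar of size $\bigO(k+1)$, and $\delta(P_k)\le32$. Moreover, $|\sum_j(-1)^{P_k[j]}\zeta^j|\le\sqrt{2^{k+1}}$ for every complex $\zeta$ with $|\zeta|=1$.
\end{lemma}
\begin{proof}
For $j\le k$, the string $P_k$ is a concatenation of copies of $P_j$, $Q_j$, $\overline{P_j}$, and $\overline{Q_j}$. This gives the grammar. Taking $\ell\le2^j<2\ell$, it also gives $\cnt_\ell(P_k)\le16\cdot2^j\le32\ell$. By the parallelogram law and induction, the squared moduli of the sums for $P_k$ and $Q_k$ add up to $2^{k+1}$.
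\end{proof}

\subsection{Model of Computation}

Words have $w=\Theta(\log n)$ bits, except in Section~\ref{sec:walks}, where $w$ is arbitrary. Upper bounds are for the word RAM. We use fusion trees~\cite{FW93}, which answer predecessor queries on $\log^{\bigO(1)}n$ keys in constant time, and constant-time range minimum queries~\cite{FH11}. Both take linear space.

Lower bounds are for the cell-probe model, in which the query time is the worst-case number of cells read. The query algorithm may depend on all parameters. In a \emph{bounded-error} data structure, the preprocessing and the query algorithm share a random string, and each query on each input is answered correctly with probability at least $2/3$.

\section{Technical Overview}\label{sec:overview}

\subsection{Overview of the Lower Bounds}

Our hard problem is to follow a walk through $d=\Theta(\log\mu)$ layers of $W=\Theta(\delta)$ nodes. Fixed expander steps alternate with input-dependent steps. Each node has a \emph{slot} with a pointer and a weight, which together hold $\Theta(\log n)$ bits. The input therefore has as much entropy as the optimal space, up to a constant factor.

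Suppose that queries read $o(d/\log\tau)$ cells. Then a sample of cells, much smaller than the entropy of the input, answers a $2^{-d}$ fraction of the queries. The difficulty is that one answer mixes the contents of $d$ slots, so it is not clear how much the sample reveals.

\begin{description}
\item[\normalfont\itshape Observation: Every dense set of walks contains a large triangular system.]
By expansion, a $4^{-d}$ fraction of the walks visits $\Omega(dW)$ slots. Hence some visited slot is used by only an $\bigO(1/W)$ fraction of these walks. We erase this slot, discard the walks through it, and repeat. Starting from density $2^{-d}$, we can erase $\Omega(dW)$ slots. They can be restored in reverse order, each from one answer. This compresses the input beyond its entropy.
\end{description}

We turn the layers into the levels of a grammar. Long blank runs between the children of each rule keep the substring complexity at $\bigO(W)$ rather than $\bigO(dW)$. Random access follows walks from the root to a leaf, whereas the lexicographic order of suffixes follows them from a leaf to the root. A random access query returns only one symbol, so in that case the leaves hold codewords of a list-decodable code.

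\subsection{Overview of the LCE Upper Bound}

A block tree maps any position to one with the same context of length $b$ inside a region of total length $\bigO(\delta b)$, for $\bigO(\opt)$ scales $b$. At each scale, we store a structure that computes an LCE value in constant time, provided that the value is known to be at least $2b/\tau$. The next smaller scale checks this condition, so no binary search is needed.

\section{Walk Queries}\label{sec:walks}

\subsection{Problem Definition}

Fix a perfect square $W\ge128$ and integers $d\ge12$ and $K\ge1$. Let $V=[0\dd W)$, $N=WK$, and $H=dW\log N$, and take $\rho_0,\dots,\rho_{D-1}$ from Theorem~\ref{th:expander}. Throughout this section, we assume
\begin{equation}\label{eq:assume}
2^{17}D^d\le N^{1/20}.
\end{equation}

\begin{definition}[Systems and walks]
A \emph{system} consists of permutations $\pi_1,\dots,\pi_d$ of $V$ and functions $\omega_1,\dots,\omega_d:V\to[0\dd K)$. A \emph{slot} is a pair $(i,u)\in[1\dd d]\times V$. Its \emph{content} is the pointer $\pi_i(u)$ and the weight $\omega_i(u)$.

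A \emph{walk} is a tuple $q=(v_0,x_1,\dots,x_d)$ in $\Walks=V\times[0\dd D)^d$. In a given system, it defines
\[
u_i=\rho_{x_i}(v_{i-1})\quad\text{and}\quad v_i=\pi_i(u_i)\qquad\text{for }i\in[1\dd d].
\]
The walk \emph{visits} the $d$ slots $(i,u_i)$. Its \emph{outcome} is $\out(q)=(v_d,\sum_i\omega_i(u_i))$, an element of $\Gamma=V\times[0\dd d(K-1)]$.
\end{definition}

\begin{definition}[Good code]
A map $C:\Gamma\to\Sigma^L$ is a \emph{good code} if, for every $Y\subseteq[1\dd L]$ with $|Y|\ge2^{-d}L$ and every $f:Y\to\Sigma$, at most $N^{0.9}$ outcomes $\alpha$ satisfy $C(\alpha)[y]=f(y)$ for at least $0.6|Y|$ positions $y\in Y$.
\end{definition}

For example, the identity map, with $L=1$ and $\Sigma=\Gamma$, is a good code.

\begin{framed}
\noindent\textsc{Indexing for Walk Queries}\\
\textbf{Input:} A system.\\
\textbf{Output:} A data structure for one of the following query types.
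\begin{itemize}
\item \emph{Code queries}, for a fixed good code $C$: given $q\in\Walks$ and $y\in[1\dd L]$, return $C(\out(q))[y]$.
\item \emph{Verification queries}: given $q\in\Walks$ and $\alpha\in\Gamma$, decide whether $\out(q)=\alpha$.
\end{itemize}
\end{framed}

\subsection{Lower Bound}

The first lemma is the standard hitting bound for expander walks~\cite{AKS87}.

\begin{lemma}\label{lm:hit}
In every system, any set of more than $4^{-d}|\Walks|$ walks visits more than $dW/64$ distinct slots.
\end{lemma}
\begin{proof}
Consider a set of at most $dW/64$ slots, with $\beta_iW$ of them in layer $i$. Let $\Pi_i$ be the coordinate projection onto those in layer $i$, and let $\mathbf M_i=\mathbf P_{\pi_i}\Pi_i\mathbf G$. Then $\|\mathbf M_i\|\le\|\Pi_i\mathbf J\|+\frac18=\sqrt{\beta_i}+\frac18$. Let $\mathbf p$ be the uniform distribution on $V$, so that $\|\mathbf p\|_2=W^{-1/2}$. The fraction of walks that visit only the given slots is
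\[
\|\mathbf M_d\cdots\mathbf M_1\mathbf p\|_1\le\sqrt W\,\|\mathbf M_d\cdots\mathbf M_1\mathbf p\|_2\le\prod_{i=1}^d\big(\sqrt{\beta_i}+\tfrac18\big)\le\Big(\sqrt{\tfrac1d\textstyle\sum_i\beta_i}+\tfrac18\Big)^d\le4^{-d}.
\]
The third inequality uses the AM--GM inequality and the concavity of the square root.
\end{proof}

\begin{lemma}\label{lm:triangular}
Let $k=\lceil dW/128\rceil$. In every system, any set $\Omega$ of at least $2^{-d}|\Walks|$ walks contains walks $q_1,\dots,q_k$ for which there are slots $e_1,\dots,e_k$ such that $q_j$ visits $e_j$ and none of $e_1,\dots,e_{j-1}$.
\end{lemma}
\begin{proof}
Let $\Omega_j$ consist of the walks in $\Omega$ that avoid $e_1,\dots,e_{j-1}$. We maintain the invariant
\[
|\Omega_j|\ge2^{-d-128(j-1)/W}|\Walks|.
\]
For $j\le k$, we have $j-1<dW/128$, so $|\Omega_j|>4^{-d}|\Walks|$. By Lemma~\ref{lm:hit}, the $d|\Omega_j|$ visits made by $\Omega_j$ fall on more than $dW/64$ slots. Hence some slot $e_j$ is visited by at least one walk $q_j\in\Omega_j$ and by at most $64|\Omega_j|/W$ walks of $\Omega_j$. Since $1-z\ge4^{-z}$ for $z\in[0,\frac12]$ and $W\ge128$, we obtain $|\Omega_{j+1}|\ge2^{-128/W}|\Omega_j|$.
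\end{proof}

The next lemma is the core of the paper. Its set of correctly predicted walks may depend on the system.

\begin{lemma}\label{lm:list}
Let $\Lambda$ assign to each walk $q$ a list $\Lambda(q)$ of at most $N^{0.9}$ outcomes. The fraction of systems in which $\out(q)\in\Lambda(q)$ holds for at least $2^{-d}|\Walks|$ walks $q$ is at most $2^{-H/2560}$.
\end{lemma}
\begin{proof}
The proof has three steps.
\begin{enumerate}
\item \emph{Encoding.} Given such a system, apply Lemma~\ref{lm:triangular} to $\Omega=\{q:\out(q)\in\Lambda(q)\}$. We write down:
\begin{itemize}
\item the unordered set $E=\{e_1,\dots,e_k\}$,
\item the contents of all slots outside $E$, and
\item for each slot $e_j\in E$, taken in a fixed order of all slots, the labels $x_1,\dots,x_d$ of $q_j$ and the index of $\out(q_j)$ in $\Lambda(q_j)$.
\end{itemize}
The starting nodes of the walks are not written down.

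\item \emph{Decoding.} Call a slot \emph{known} if its content is available, and consider tracing a walk with given labels backward. From $u_i$ we get $v_{i-1}=\rho_{x_i}^{-1}(u_i)$. From $v_i$ we get $u_i$ by looking for a known slot of layer $i$ with pointer $v_i$. As $\pi_i$ is injective, this search succeeds exactly when $(i,u_i)$ is known.

For an unknown slot $(i,u)\in E$, the decoder tries the following. It traces the associated walk $q$ backward from $u_i=u$ to $v_0$. This identifies $q$, so the stored index gives $\out(q)=(v_d,s)$. It then traces backward from $v_d$ to $v_i$, and sets
\[
\pi_i(u)=v_i,\qquad\omega_i(u)=s-\textstyle\sum_{i'\ne i}\omega_{i'}(u_{i'}).
\]
The attempt succeeds exactly when all other slots visited by $q$ are known, and the result is then correct. It succeeds for the unknown slot $e_j$ with the largest $j$, because $q_j$ avoids $e_1,\dots,e_{j-1}$. By trying all unknown slots repeatedly, the decoder recovers the system.

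\item \emph{Counting.} There are $(W!\,K^W)^d$ systems and at most $\binom{dW}k\le(128e)^k$ sets $E$. If $E$ has $k_i$ slots in layer $i$, the remaining slots have $(W!\,K^W)^d/(K^k\prod_ik_i!)$ possible contents. By convexity,
\[
K^k\prod_ik_i!\ge K^k\prod_i(k_i/e)^{k_i}\ge\Big(\frac{Kk}{ed}\Big)^k\ge\Big(\frac N{128e}\Big)^k.
\]
The last part of the encoding has at most $(D^dN^{0.9})^k$ values. By $(128e)^2<2^{17}$ and~\eqref{eq:assume}, the fraction of encoded systems is at most
\[
\big(2^{17}D^dN^{-0.1}\big)^k\le N^{-k/20}\le2^{-H/2560}.\qedhere
\]
\end{enumerate}
\end{proof}

\begin{theorem}\label{th:walks}
Consider a bounded-error data structure for code queries, or a deterministic data structure for verification queries. If it uses $S\le2^w$ cells of $w$ bits and has query time $t$, then
\[
t=\Omega\Big(\min\Big\{\frac Hw,\ \frac d{\log(2+Sw/H)}\Big\}\Big).
\]
\end{theorem}
\begin{proof}
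Let $R=\lfloor H/(10^4w)\rfloor$. If $2t>R$, we are done, so assume $2t\le R$. If $S<R$, add unused cells to make $S=R$. We may assume that each query reads exactly $t$ distinct cells.

A \emph{sample} is a set of $R$ addresses together with their contents. There are at most $\binom SR2^{Rw}\le2^{2Rw}\le2^{H/5000}$ samples. A sample \emph{resolves} a query if the query algorithm, run on the sample, reads only sampled cells. A uniformly random set of $R$ cells resolves any given query with the same probability
\[
\theta=\prod_{j=0}^{t-1}\frac{R-j}{S-j}\ge\Big(\frac R{2S}\Big)^t.
\]
Suppose that $\theta\ge40\cdot2^{-d}$. We assign to every sample lists $\Lambda$ as in Lemma~\ref{lm:list}. We then show that at least a $1/21$ fraction of the systems have a sample whose lists contain $\out(q)$ for at least $2^{-d}|\Walks|$ walks.
\begin{itemize}
\item \emph{Code queries.} By Markov's inequality, we can fix the random string so that, for at least a $1/21$ fraction of the systems, at most a $0.35$ fraction of the queries $(q,y)$ are answered incorrectly. Given a sample, let $Y_q$ be the set of $y$ for which $(q,y)$ is resolved, and let $f_q(y)$ be the answer returned. If $|Y_q|\ge2^{-d}L$, let $\Lambda(q)$ contain the outcomes whose codewords agree with $f_q$ on at least $0.6|Y_q|$ positions. Otherwise, let $\Lambda(q)=\emptyset$. The code is good, so $|\Lambda(q)|\le N^{0.9}$.

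Fix one of these systems and let $c_q$ be the number of correct answers within $Y_q$. For a random set of $R$ cells,
\[
\mathbb E\Big[\sum_q(c_q-0.6|Y_q|)\Big]\ge(0.65-0.6)\,\theta L|\Walks|\ge2\cdot2^{-d}L|\Walks|.
\]
Choose a sample that attains the expectation. Each term is at most $L$, so at least $2^{-d}|\Walks|$ terms are at least $2^{-d}L$. For each such walk, $|Y_q|\ge2^{-d}L$ and $c_q\ge0.6|Y_q|$, and hence $\out(q)\in\Lambda(q)$.

\item \emph{Verification queries.} Let $\Lambda(q)=\{\alpha\}$ if $\alpha$ is the only outcome for which $(q,\alpha)$ is resolved with a positive answer, and $\Lambda(q)=\emptyset$ if there is no such $\alpha$. For every system, some sample resolves at least $\theta|\Walks|$ of the queries $(q,\out(q))$. All answers are correct, so $\Lambda(q)=\{\out(q)\}$ for these walks.
\end{itemize}
By Lemma~\ref{lm:list} and a union bound over the samples, the fraction of such systems is at most $2^{H/5000-H/2560}$. This is less than $1/21$, because~\eqref{eq:assume} gives $H\ge128\cdot340$. We have reached a contradiction.

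Thus $\theta<40\cdot2^{-d}$. This forces $t\ge1$, and hence $R\ge2$ and $R=\Theta(H/w)$. It also gives $t\log(2S/R)>d-6\ge d/2$, which proves the claim.
\end{proof}

\section{Encoding Walks in Texts}\label{sec:texts}

\subsection{Choice of Parameters}\label{sec:params}

Fix $n,\sigma,\delta,\tau$ as in Theorem~\ref{th:lower}. Each query type needs at least one probe to tell $\zero^n$ from $\zero^{n-1}\one$. We may therefore assume that $\tau\le\mu$ and that $\mu$ exceeds a large absolute constant. Since $\mu\le n$, the length $n$ is large as well.

Let $c_0$ be an absolute constant, fixed below, and let $\delta_0=144c_0$. We set:
\begin{itemize}
\item $W=M^2$, the largest perfect square not exceeding $\delta/c_0$;
\item $d$, the largest integer with $(6D)^d\le\mu^{1/200}$;
\item $K=\lceil n^{1/8}\rceil$ if $W\le\sqrt n$ (the \emph{narrow case}), and $K=1$ otherwise (the \emph{wide case}).
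\end{itemize}
In both cases $n^{1/8}\le N\le n$. Hence~\eqref{eq:assume} holds and $H=\Theta(\delta\log\mu\log n)$.

\begin{lemma}\label{lm:transfer}
Suppose that each system is mapped to a string over $[0\dd\sigma)$ of substring complexity $\bigO(W)$ and length $\bigO(WKd(6D)^d\log_\sigma n)$. Then padding this string with copies of one symbol gives a text in $\Texts$.

Suppose also that each code query (resp.\ verification query) can be answered by one string query on this text, where the translation of queries and answers does not depend on the system. Then every bounded-error (resp.\ deterministic) data structure for these string queries that uses $\bigO(\tau\cdot\delta\log\mu)$ words has query time $\Omega(\log_\tau\mu)$.
\end{lemma}
\begin{proof}
The length is $\bigO(n^{5/8+1/200}\log^2n)$ in the narrow case. In the wide case it is $\bigO(nd\mu^{-199/200})$, because $\delta\log_\sigma n=n/\mu$. Both bounds are below $n$. By~\eqref{eq:concat}, the padded text has substring complexity $\bigO(W)$. We use this lemma for finitely many constructions, with absolute hidden constants, and choose $c_0$ so that this complexity is always at most $c_0W\le\delta$.

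The data structure has $S\le n^{\bigO(1)}$ cells, so we may enlarge $w$ by a constant factor to ensure $S\le2^w$. Now apply Theorem~\ref{th:walks}, with $d=\Theta(\log\mu)$, $H/w=\Omega(\log\mu)$, and $Sw/H=\bigO(\tau)$.
\end{proof}

\subsection{Layered Texts}

\begin{definition}[Layered text]\label{def:layered}
Take a \emph{blank} symbol $\square$ and \emph{markers} $\#_0,\dots,\#_{D-1}$, not necessarily distinct. Take \emph{leaves} $A_{0,v}$, for $v\in V$, of a common length $\ell_0\ge2K$. For $i\in[1\dd d]$ and $a\in[0\dd D)$, take a permutation $\chi_{i,a}$ of $V$ and \emph{offsets} $o_{i,a}:V\to[0\dd K)$. With $\ell_i=(3D)^i\ell_0$, define
\[
A_{i,v}=\bigodot_{a=0}^{D-1}\Big(\square^{\ell_{i-1}+o_{i,a}(v)}\cdot A_{i-1,\chi_{i,a}(v)}\cdot\#_a\cdot\square^{\ell_{i-1}-o_{i,a}(v)-1}\Big),
\qquad U=\bigodot_{v=0}^{W-1}A_{d,v}.
\]
\end{definition}

We have $|A_{i,v}|=\ell_i$. An occurrence of a leaf in $U$ is specified by a root $v$ and the child indices $a_d,\dots,a_1$. It is preceded by
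\[
v\ell_d+\textstyle\sum_{i=1}^d(3a_i+1)\ell_{i-1}+s
\]
symbols, where $s$ is the sum of the offsets on its path. A system defines two layered texts.
\begin{itemize}
\item The \emph{forward text} has $\chi_{d+1-i,a}=\pi_i\circ\rho_a$ and $o_{d+1-i,a}=\omega_i\circ\rho_a$. A walk $q$ selects the root $v_0$ and the indices $a_{d+1-i}=x_i$. If $\out(q)=(v,s)$, it reaches a copy of $A_{0,v}$ preceded by $p(q)+s$ symbols, where $p(q)$ does not depend on the system.
\item The \emph{backward text} has $\chi_{i,a}=(\pi_i\circ\rho_a)^{-1}$ and $o_{i,a}=\omega_i\circ\pi_i^{-1}$. A walk $q$ selects the root $v_d$ and the indices $a_i=x_i$. This path goes through $A_{d,v_d},\dots,A_{0,v_0}$, and every leaf occurrence arises from exactly one walk. If $\out(q)=(v,s)$, the leaf is preceded by $v\ell_d+p'(q)+s$ symbols, where $p'(q)$ does not depend on the system.
\end{itemize}

\begin{lemma}\label{lm:delta}
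Every layered text satisfies $\delta(U)=\bigO(W+\sum_Z\delta(Z))$, where $Z$ ranges over the distinct leaves.
\end{lemma}
\begin{proof}
Each blank run in the rule for $A_{i,v}$ has length at least $\ell_{i-1}/2$. We bound $\cnt_\ell(U)$ in three cases.
\begin{itemize}
\item Let $\ell\le\ell_0/2$. Each leaf, together with the marker after it, has at least $\ell$ blanks on both sides. So does each marker of a higher level. Thus every length-$\ell$ substring occurs in some $\square^\ell Z\#_a\square^\ell$ or $\square^\ell\#_a\square^\ell$. By~\eqref{eq:concat}, there are $\bigO(\ell\sum_Z\delta(Z))$ of them.
\item Let $\ell_{i-1}/2<\ell\le\ell_i/2$ for some $i\in[1\dd d)$. Each $A_{i+1,v}$ begins and ends with at least $\ell$ blanks, and each marker outside these strings has at least $\ell$ blanks on both sides. Thus every length-$\ell$ substring occurs in some $A_{i+1,v}$ or $\square^\ell\#_a\square^\ell$. There are $\bigO(W\ell_{i+1})=\bigO(W\ell)$ of them.
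\item Let $\ell>\ell_{d-1}/2$. Then $\cnt_\ell(U)\le|U|=W\ell_d=\bigO(W\ell)$.\qedhere
\end{itemize}
\end{proof}

\subsection{Alphabet Reduction}

We use an encoding similar to the one in the reduction between $\Phi$ and $\Phi^{-1}$ in~\cite{KK26}. Let $\sigma'=W+D+1$, $k=\lceil\log_\sigma\sigma'\rceil$, and $\kappa=2k+3=\bigO(\log_\sigma n)$. For a symbol $c\in[0\dd\sigma')$ with base-$\sigma$ digits $c_1,\dots,c_k$, most significant first, define
\[
\phi(c)=\zero\zero\one\cdot c_1\one\cdot c_2\one\cdots c_k\one\in[0\dd\sigma)^\kappa.
\]
We extend $\phi$ to strings by concatenation. The map preserves the order of symbols. In $\phi(X)$ followed by any number of ones, $\zero\zero$ occurs exactly at the beginnings of the encoded symbols.

\begin{lemma}\label{lm:phi}
Every nonempty string $X$ over $[0\dd\sigma')$ satisfies $\delta(\phi(X))=\bigO(\delta(X)+W)$.
\end{lemma}
\begin{proof}
For $\ell<k$, there are at most $\sigma^\ell<\sigma'$ substrings of length $\ell$. For $\ell\ge k$, let $j=\lceil\ell/\kappa\rceil+1$. A length-$\ell$ substring is determined by one of $\kappa$ starting offsets and by the next $j$ symbols of $X$, or by a shorter suffix of $X$. Hence $\cnt_\ell(\phi(X))\le\kappa j(\delta(X)+1)$, and $\kappa j\le\ell+2\kappa\le11\ell$.
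\end{proof}

\section{Lower Bounds for String Queries}\label{sec:lower}

In Sections~\ref{sec:ra}--\ref{sec:sa}, we verify the hypotheses of Lemma~\ref{lm:transfer} for each query type. This proves Theorem~\ref{th:lower}. The parameters are those of Section~\ref{sec:params}.

\subsection{Random Access Queries}\label{sec:ra}

\begin{lemma}\label{lm:ra}
Each system can be mapped to a text $T\in\Texts$ so that every code query, for a fixed good code, asks for a symbol of $T$ at a position that does not depend on the system.
\end{lemma}
\begin{proof}
We take the forward text $U$ with $\square=\#_0=\dots=\#_{D-1}=\zero$ and pad it with zeros. It remains to choose the leaves.

\medskip\noindent\emph{The narrow case.} Let $L$ be the smallest power of two with $L\ge dK$. Every leaf is the Rudin--Shapiro string $Z$ of length $2L$. Then $|U|\le4WKd(3D)^d$, and $\delta(U)=\bigO(W)$ by Lemmas~\ref{lm:rs} and~\ref{lm:delta}. If $\out(q)=(v,s)$, then $s<L$, so for $y\in[1\dd L]$ we have
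\[
T[p(q)+L+y]=Z[L+y-s]=:C(v,s)[y].
\]
To see that $C$ is good, fix $Y$ with $|Y|\ge2^{-d}L$ and $f:Y\to\{0,1\}$. Let $I$ be the set of shifts $s$ whose codeword agrees with $f$ on at least $0.6|Y|$ positions. By Lemma~\ref{lm:rs} and Parseval's identity, convolution with the sequence $((-1)^{Z[j]})_j$ has operator norm at most $2\sqrt L$. Therefore,
\[
0.2\,|Y||I|\le\sum_{y\in Y}\sum_{s\in I}(-1)^{f(y)}(-1)^{Z[L+y-s]}\le2\sqrt{L|Y||I|}.
\]
This gives $|I|\le100L/|Y|\le100\cdot2^d$. So at most $100\cdot2^dW$ outcomes agree with $f$ to this extent. This is at most $N^{0.9}$, because $N^{0.9}/W=K^{0.9}/W^{0.1}\ge n^{1/16}$ and $2^d\le n^{1/200}$.

\medskip\noindent\emph{The wide case.} Here $K=1$ and $n^{1/4}<M\le\sqrt n$. Let $m=\lceil100\log_\sigma n\rceil$ and $L=2^dm$, and note that $L\le M$. We choose strings $Z_0,\dots,Z_{M-1}\in[0\dd\sigma)^L$ and set $A_{0,v}=Z_{v\bmod M}$. Then $|U|=Wm(6D)^d$, and Lemma~\ref{lm:delta} gives $\delta(U)=\bigO(W+ML)=\bigO(W)$. If $\out(q)=(v,0)$, then
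\[
T[p(q)+y]=Z_{v\bmod M}[y]=:C(v,0)[y].
\]
We show that uniformly random strings $Z_i$ make $C$ good with positive probability. Fix $Y$ with $|Y|=j\ge m$ and $f:Y\to[0\dd\sigma)$. A random string agrees with $f$ on at least $0.6j$ positions with probability at most $\sigma^{-j/100}$. For $\sigma\le4$, this follows from Hoeffding's bound $e^{-j/50}$, and for $\sigma>4$, from the union bound $2^j\sigma^{-0.6j}$.

Let $J=\lceil\sqrt M\rceil>n^{1/8}$, and note that $M\le\sigma^{j/200}$. The probability that, for some $Y$ of size $j$ and some $f$, at least $J$ strings agree to this extent is at most
\[
(L\sigma)^j\cdot M^J\cdot\sigma^{-jJ/100}\le\big(L\sigma^{1-J/200}\big)^j\le4^{-j}.
\]
The sum over $j\ge m$ is less than $1$. Hence we can fix the strings so that fewer than $\sqrt M$ of them agree with any $f$ on $0.6|Y|$ positions. These strings account for at most $M^{3/2}=N^{3/4}$ outcomes.
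\end{proof}

By Lemma~\ref{lm:transfer}, this proves Theorem~\ref{th:lower} for random access.

\subsection{Inverse Suffix Array Queries}\label{sec:isa}

We use the reduction from random access of~\cite{KK26} on the text $T$ of Lemma~\ref{lm:ra}. The maps $\chi_{i,a}$ are permutations, so each $v\in V$ labels exactly $D^d$ leaf occurrences. The number of occurrences of each symbol in $T$ therefore does not depend on the system. These numbers and $\ISA_T[j]$ determine $T[j]$, since suffixes are sorted by their first symbol. Thus one $\ISA$ query answers one code query, and Lemma~\ref{lm:transfer} applies.

\subsection{Longest Common Extension (LCE) Queries}\label{sec:lce}

If $\sigma=2$, or if we are in the narrow case, the text of Lemma~\ref{lm:ra} is binary and starts with $\zero$. As in~\cite{KK26}, $T[j]=\zero$ holds if and only if $\LCE_T(1,j)\ge1$. Hence one LCE query answers one code query.

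In the wide case with arbitrary $\sigma$, take the forward text $U$ in which the blank and all markers equal $W$ and $A_{0,v}=v\,\square$. Let $X=U\cdot\bigodot_{v=0}^{W-1}v$, and let $T$ be $\phi(X)$ padded with ones. By~\eqref{eq:concat} and Lemmas~\ref{lm:delta} and~\ref{lm:phi}, the string $\phi(X)$ has substring complexity $\bigO(W)$. Its length is $\bigO(\kappa W(3D)^d)$. We have $\out(q)=(v,0)$ if and only if $X[p(q)+1]=X[|U|+v+1]$, that is,
\[
\LCE_T\big(\kappa p(q)+1,\ \kappa(|U|+v)+1\big)\ge\kappa.
\]
So one LCE query answers one verification query. In both cases, Lemma~\ref{lm:transfer} applies.

\begin{remark}\label{rm:hash}
Mapping each symbol to one of four letters at random does not increase $\delta(T)$, and it preserves any given LCE value with probability at least $3/4$. For $\sigma=n$ and $\delta=n/\log n$, Theorem~\ref{th:upper} thus gives bounded-error LCE queries in constant time and $\bigO(\delta)$ space. Deterministic queries need $\Omega(\log\log n)$ time in this space.
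\end{remark}

\subsection{Suffix Array and LCP Array Queries}\label{sec:sa}

Take the backward text $U$ with $\#_a=W+a$, $\square=W+D$, and $A_{0,v}=v\,\square^{2K-1}$. Let $X=U\#_0U\#_1$, and let $T$ be $\phi(X)$ padded with ones. By~\eqref{eq:concat} and Lemmas~\ref{lm:delta} and~\ref{lm:phi}, the string $\phi(X)$ has substring complexity $\bigO(W)$. Its length is $\bigO(\kappa WK(3D)^d)$.

Let $j(q)$ be the position in $U$ at which the leaf of the walk $q$ starts. Let $\rk(q)\in[1\dd|\Walks|]$ be the lexicographic rank of the tuple $q$.

\begin{lemma}\label{lm:sa}
For every walk $q$,
\[
\SA_T[2\rk(q)-1]=\kappa(j(q)-1)+1\qquad\text{and}\qquad\big\lfloor\LCP_T[2\rk(q)]/\kappa\big\rfloor=|U|-j(q)+1.
\]
\end{lemma}
\begin{proof}
The suffixes of $X$ that start with a symbol smaller than $W$ begin at the positions $j(q)$ and $j(q)+|U|+1$. We call them the two suffixes of $q$. We proceed in three steps.
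\begin{enumerate}
\item Let $q$ precede $q'$ lexicographically. If their starting nodes differ, their suffixes differ in the first symbol. Otherwise, let $i$ be the first index with $x_i\ne x_i'$. The two walks share $v_0,\dots,v_{i-1}$ and $x_1,\dots,x_{i-1}$, so their leaves lie at the same position within copies of $A_{i-1,v_{i-1}}$. These copies are followed by $\#_{x_i}$ and $\#_{x'_i}$, respectively. In both cases, each suffix of $q$ is smaller than each suffix of $q'$, and the mismatch lies inside $X$.
\item The two suffixes of $q$ share $|U|-j(q)+1$ symbols and then continue with $\#_0$ and $\#_1$, respectively.
\item The smallest suffixes of $T$ are those that start with $\zero\zero$, and they correspond to the suffixes of $X$. Since $\phi$ preserves the order of symbols, the first $2|\Walks|$ of them correspond to the suffixes above, in the same order. The two suffixes of $q$ thus have ranks $2\rk(q)-1$ and $2\rk(q)$, and both formulas follow.\qedhere
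\end{enumerate}
\end{proof}

One SA query or one LCP query therefore reveals $j(q)=v\ell_d+p'(q)+s+1$, where $(v,s)=\out(q)$. As $0\le s<\ell_d$, this determines $\out(q)$. The identity code is good, so Lemma~\ref{lm:transfer} applies. This completes the proof of Theorem~\ref{th:lower}.

\subsection{Random Access in Grammars}

\begin{proof}[Proof of Corollary~\ref{cr:grammar}]
We may assume that $\mu_g$ is large. The texts of Lemma~\ref{lm:ra} have run-length grammars of size at most $c_1Wd$, for an absolute constant $c_1$. Indeed, Definition~\ref{def:layered} has $dW$ rules with $\bigO(1)$ runs each and a start rule of size $\bigO(W)$. The leaves cost $\bigO(W+ML)=\bigO(W)$ in the wide case. In the narrow case they cost $\bigO(W+\log n)$, and there $d=\Theta(\log n)$.

Set $\delta=g/(3c_1\log\mu_g)$. If $g_0$ is large enough, then $\delta\ge\delta_0$. We have $\mu_g\le\mu\le\mu_g^3$, so the grammars have size at most $c_1\delta\log\mu\le g$, and $g=\bigO(\delta\log\mu)$. The proof in Section~\ref{sec:ra} uses only these texts, so it gives the claim for run-length grammars.

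For ordinary grammars, add nonterminals for $\zero^1,\dots,\zero^K$, for $\zero^{\ell_i}$ and $\zero^{\ell_i-K}$ with $i<d$, and for the final padding. Every run in a rule is a concatenation of $\bigO(1)$ of these. They cost $\bigO(K+\log^2n)$ in total. If $g\ge\sqrt n$, this is $\bigO(W)$, and the same argument applies with a larger $c_1$. If $n^\epsilon\le g<\sqrt n$, use the binary instances of length $\lfloor g/2\rfloor^2$ and grammar size $\lfloor g/2\rfloor$, and append zeros at an extra cost of $\bigO(\log n)\le g/2$. This gives $\Omega(\log_\tau g)=\Omega(\log_\tau n)$.
\end{proof}

\section{Upper Bounds}\label{sec:upper}

We may assume that $\tau$ is an integer not exceeding $n$. In this section, strings are extended to the right by pairwise distinct new symbols, called \emph{sentinels}. This does not change the LCE value of two distinct positions in $[1\dd n]$.

\subsection{Block Trees}

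We use the following form of block trees~\cite{BCG21,KNP23}. Let $X$ have length $n$ and $\delta(X)\le\delta$. For an integer $b_0\ge1$, let $b_k=b_0\tau^k$, and let $h\ge1$ be minimal with $b_h\ge n/\delta$. The \emph{level-$k$ blocks} are the intervals $(jb_k\dd(j+1)b_k]$ that meet $[1\dd n]$.

\begin{lemma}\label{lm:blocks}
One can declare $\bigO(\delta)$ blocks of each level $k\in[0\dd h]$ \emph{active} and store $\bigO(\tau\delta h)$ words so that the following holds. Given $i\in[1\dd n]$, in $\bigO(h)$ time we obtain positions $i=i_h,i_{h-1},\dots,i_0$ in $[1\dd n]$ such that
\[
X[i_k\dd i_k+2b_k)=X[i\dd i+2b_k),
\]
together with a pointer to an active level-$k$ block containing $i_k$, for each $k$.
\end{lemma}
\begin{proof}
All level-$h$ blocks are active. Let $k<h$ and $\ell=3b_k$. Call a position $p\le n$ \emph{leftmost} if $X[p\dd p+\ell)$ has no earlier occurrence. If $p>\ell$ is leftmost, then for every $j\in[p-\ell\dd p]$, the fragment $X[j\dd j+2\ell)$ has no earlier occurrence either. At most $2\ell(\delta+1)$ positions $j\le n$ have this property, and each is charged by $\bigO(1)$ blocks. Hence $\bigO(\delta)$ level-$k$ blocks contain a leftmost position. We activate these blocks and their successors.

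Consider a level-$k$ block with first position $p$ that lies inside an active level-$(k+1)$ block. We store the start $p'\le p$ of the leftmost occurrence of $X[p\dd p+3b_k)$, and pointers to the active level-$k$ block containing $p'$ and to its successor. If $i_{k+1}$ lies in the considered block, we set $i_k=i_{k+1}-p+p'$. This preserves the next $2b_k$ symbols, and the claim follows by induction.
\end{proof}

\subsection{Random Access and LCE Queries}\label{sec:lce-upper}

The next lemma adapts the LCE algorithm of~\cite{KK19}. Its sampled positions are sparse in every block, which lets us find them in constant time.

\begin{lemma}\label{lm:anchors}
Let $T$ have length $n$, let $b\le n$, and consider $m\le n$ intervals of length $b$ that start in $[1\dd n]$. There is a data structure of $\bigO(m)$ words that, given positions $i\ne j$ with $\LCE_T(i,j)\ge2b$ and pointers to intervals containing them, returns $\LCE_T(i,j)$ in $\bigO(1)$ time.
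\end{lemma}
\begin{proof}
Call a position $p$ \emph{periodic} if $T[p\dd p+b)$ has a period at most $b/3$. Call $p>1$ a \emph{boundary} if exactly one of $p-1$ and $p$ is periodic. Call $i$ \emph{clean} if $[i\dd i+b)$ contains no periodic position. Order the distinct length-$b$ substrings that start in $[1\dd3n]$ uniformly at random, and let the \emph{priority} of $p$ be the rank of $T[p\dd p+b)$.

For clean $i$, let the \emph{anchor} $\anc(i)$ be the leftmost position of minimum priority in $[i\dd i+b)$. Otherwise, let $\anc(i)$ be the first boundary after $i$, which exists because of the sentinels. We proceed in four steps.
\begin{enumerate}
\item \emph{Periodicity.} If two periodic positions are at distance at most $b/3$, their fragments overlap in at least $2b/3$ symbols. By the periodicity lemma~\cite{FW65}, they have the same shortest period, and their union has this period. All positions between them are then periodic. It follows that any $2b$ consecutive positions contain $\bigO(1)$ boundaries. Also, two occurrences of a nonperiodic length-$b$ string start more than $b/3$ apart, so at most three start within any $b+1$ consecutive positions.

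\item \emph{Anchors determine the answer.} Let $\LCE_T(i,j)\ge2b$, $x=\anc(i)-i$, and $y=\anc(j)-j$. We claim that
\begin{equation}\label{eq:anchors}
\LCE_T(i,j)=\begin{cases}x+\LCE_T(\anc(i),\anc(j))&\text{if }x=y,\\ \min(x,y)+b-1&\text{otherwise.}\end{cases}
\end{equation}
If $[i\dd i+b)$ contains a nonperiodic position, then $x<b$ and $x$ is determined by $T[i\dd i+2b)$. So $x=y$ and~\eqref{eq:anchors} holds. Otherwise, let $z$ be the shortest period of $T[i\dd i+b)=T[j\dd j+b)$. By Step~1, the longest fragments with period $z$ that start at $i$ and at $j$ have lengths $x+b-1$ and $y+b-1$. This again gives~\eqref{eq:anchors}.

\item \emph{Anchors change rarely.} Fix one of the intervals. Unless $i$ and $i+1$ are both clean, $\anc(i)\ne\anc(i+1)$ requires $i+1$ or $i+b$ to be a boundary. This happens $\bigO(1)$ times in the interval. If both are clean, a change requires the minimum priority in $[i\dd i+b]$ to be attained at $i$ or at $i+b$. At least $b/3$ distinct strings start there, so this has probability at most $6/b$. The expected number of changes in the interval is thus $\bigO(1)$.

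Next, let $c$ be the last position of the interval, and scan $b$ positions from $c$ to the left, and separately to the right. Call a string a \emph{record} if, when first seen in a scan, it has a smaller priority than all strings seen before. For clean $i$, the range $[i\dd i+b)$ contains $c$, so the string at $\anc(i)$ is a record. The number of records in a scan is a sum of independent indicators with mean at most $1+\ln n$. By the Chernoff bound, it is $\bigO(\log n)$ with probability at least $1-\frac1{8n}$. In that event, Step~1 shows that clean positions have $\bigO(\log n)$ distinct anchors. The clean positions form $\bigO(1)$ stretches, and $\anc$ is nondecreasing on each stretch. So there are $\bigO(\log n)$ changes in the interval.

By Markov's inequality and a union bound, some order gives $\bigO(m)$ changes in total and $\bigO(\log n)$ changes in each interval. We fix such an order.

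\item \emph{The data structure.} For each interval, we store the positions where $\anc$ changes in a fusion tree, along with the anchors. We sort the suffixes that start at the $\bigO(m)$ anchors. We store their ranks, the LCE values of neighbors in this order, and a range minimum structure over these values. This gives $\anc(i)$, $\anc(j)$, and the LCE value of two distinct anchors in $\bigO(1)$ time. We then apply~\eqref{eq:anchors}.\qedhere
\end{enumerate}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:upper} for random access and LCE queries]
Let $b_0=\lceil\log_\sigma n\rceil$, so that $h\le\opt$. The data structure has three components:
\begin{enumerate}
\item the structure of Lemma~\ref{lm:blocks} for $T$;
\item for each active level-$0$ block with first position $p$, the part of $T[p\dd p+3b_0)$ before the sentinels, packed into $\bigO(1)$ words;
\item for each $k\in[1\dd h]$, the structure of Lemma~\ref{lm:anchors} with $b=b_{k-1}$, built for the $\bigO(\tau\delta)$ level-$(k-1)$ blocks that lie inside active level-$k$ blocks.
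\end{enumerate}
The total size is $\bigO(\tau\delta h)$ words. A random access query returns $T[i]=T[i_0]$.

For an LCE query with $i\ne j$, we compute all positions $i_k$ and $j_k$. By Lemma~\ref{lm:blocks},
\[
\lambda_k:=\min(\LCE_T(i,j),2b_k)=\min(\LCE_T(i_k,j_k),2b_k).
\]
We obtain $\lambda_0$ in $\bigO(1)$ time from the packed strings and from $i_0$ and $j_0$, which locate the sentinels. Then, for $k=1,\dots,h$, we do the following. If $\lambda_{k-1}<2b_{k-1}$, we return $\lambda_{k-1}$. Otherwise, $\LCE_T(i_k,j_k)\ge2b_{k-1}$. If $i_k=j_k$, then $\lambda_k=2b_k$. If not, the third component gives $\LCE_T(i_k,j_k)$ and hence $\lambda_k$. For $k=h$, the value $\LCE_T(i_h,j_h)$ is the answer itself. The query takes $\bigO(h)$ time.
\end{proof}

\subsection{Suffix Array, Inverse Suffix Array, and LCP Array Queries}\label{sec:sa-upper}

This part follows~\cite{GNP20}; we include it to cover every $\tau$. Append a unique smallest symbol $\$$ to $T$. The arrays of $T$ are obtained from those of $T\$$ by shifting indices or values by one, so below all arrays refer to $T\$$. Let $\BWT[i]$ be the symbol that cyclically precedes position $\SA[i]$. Call $i$ a \emph{head} if $i=1$ or $\BWT[i]\ne\BWT[i-1]$, and let $r$ be the number of heads. By~\cite{KK20}, $r=\bigO(\delta\log^2n)$.

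\begin{lemma}[Based on~\cite{GNP20}]\label{lm:diff}
For $F\in\{\SA,\ISA,\LCP\}$, the string $\Delta$ given by $\Delta[j]=F[j+1]-F[j]$ for $j\in[1\dd n]$ satisfies $\delta(\Delta)=\bigO(r)$.
\end{lemma}
\begin{proof}
If $i$ is not a head, then the suffixes at $\SA[i-1]-1$ and $\SA[i]-1$ exist, are lexicographically consecutive, and share $\LCP[i]+1$ symbols.

Suppose that $(i\dd i+\ell]$ contains no head. Then some $i'$ satisfies $\SA[i'+o]=\SA[i+o]-1$ for $o\in[0\dd\ell]$ and $\LCP[i'+o]=\LCP[i+o]+1$ for $o\in[1\dd\ell]$. We repeat this step until the range contains a head, which must happen because the SA values decrease. Up to an additive constant, the fragments $\SA[i\dd i+\ell]$ and $\LCP(i\dd i+\ell]$ thus take at most $r\ell$ values each.

Suppose next that none of $\ISA[j+1],\dots,\ISA[j+\ell]$ is a head. By the first observation, the lexicographic predecessors of the suffixes at $j,\dots,j+\ell$ start at consecutive positions $j',\dots,j'+\ell$. So $\ISA[j'+o]=\ISA[j+o]-1$ for $o\in[0\dd\ell]$. Repeating as before, the fragments $\ISA[j\dd j+\ell]$ take at most $r\ell$ values up to an additive constant. In all three cases, $\cnt_\ell(\Delta)=\bigO(r\ell)$.
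\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:upper} for SA, $\ISA$, and LCP queries]
We apply Lemma~\ref{lm:blocks} to $\Delta$ with $b_0=1$, with a bound $\delta'=\Theta(\delta\log^2n)$ in place of $\delta$, and with $\tau'=\lceil\tau/\log^2n\rceil\ge\tau^{\epsilon/(2+\epsilon)}$ in place of $\tau$. Since $n/\delta\le\mu\log n\le\mu\tau$, we have $h=\bigO(\opt)$. The size is $\bigO(\tau'\delta'h)=\bigO(\tau\delta h)$.

With each pair $(p,p')$ in the proof of Lemma~\ref{lm:blocks}, we also store $F[p]-F[p']$. This value equals $F[i_{k+1}]-F[i_k]$, because $\Delta[p\dd i_{k+1})=\Delta[p'\dd i_k)$. Finally, we store $F[n+1]$ and the value of $F$ at each active level-$0$ block. Then $F[i]$ is the sum of $F[i_0]$ and $h$ stored differences.
\end{proof}

\begin{thebibliography}{GGKS26}
\small
\bibitem[AKS87]{AKS87} M.~Ajtai, J.~Koml\'os, and E.~Szemer\'edi. Deterministic simulation in LOGSPACE. In \emph{STOC}, 1987.
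\bibitem[BCG+21]{BCG21} D.~Belazzougui, M.~C\'aceres, T.~Gagie, P.~Gawrychowski, J.~K\"arkk\"ainen, G.~Navarro, A.~Ord\'o\~nez, S.~J. Puglisi, and Y.~Tabei. Block trees. \emph{J. Comput. Syst. Sci.}, 2021.
\bibitem[BLR+15]{BLR15} P.~Bille, G.~M. Landau, R.~Raman, K.~Sadakane, S.~R. Satti, and O.~Weimann. Random access to grammar-compressed strings and trees. \emph{SIAM J. Comput.}, 2015.
\bibitem[DK26]{DK26} A.~Duyster and T.~Kociumaka. Random access in grammar-compressed strings: Optimal trade-offs in almost all parameter regimes. In \emph{ICALP}, 2026. arXiv:2602.10864.
\bibitem[FH11]{FH11} J.~Fischer and V.~Heun. Space-efficient preprocessing schemes for range minimum queries on static arrays. \emph{SIAM J. Comput.}, 2011.
\bibitem[FW65]{FW65} N.~J. Fine and H.~S. Wilf. Uniqueness theorems for periodic functions. \emph{Proc. Amer. Math. Soc.}, 1965.
\bibitem[FW93]{FW93} M.~L. Fredman and D.~E. Willard. Surpassing the information theoretic bound with fusion trees. \emph{J. Comput. Syst. Sci.}, 1993.
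\bibitem[GG81]{GG81} O.~Gabber and Z.~Galil. Explicit constructions of linear-sized superconcentrators. \emph{J. Comput. Syst. Sci.}, 1981.
\bibitem[GGKS26]{GGKS26} K.~Gajulapalli, A.~Golovnev, S.~King, and S.~Saraogi. Online orthogonal vectors revisited. arXiv:2605.04798, 2026.
\bibitem[GNP20]{GNP20} T.~Gagie, G.~Navarro, and N.~Prezza. Fully functional suffix trees and optimal text searching in BWT-runs bounded space. \emph{J. ACM}, 2020.
\bibitem[GT00]{GT00} R.~Gennaro and L.~Trevisan. Lower bounds on the efficiency of generic cryptographic constructions. In \emph{FOCS}, 2000.
\bibitem[HLW06]{HLW06} S.~Hoory, N.~Linial, and A.~Wigderson. Expander graphs and their applications. \emph{Bull. Amer. Math. Soc.}, 2006.
\bibitem[KK19]{KK19} D.~Kempa and T.~Kociumaka. String synchronizing sets: Sublinear-time BWT construction and optimal LCE data structure. In \emph{STOC}, 2019.
\bibitem[KK20]{KK20} D.~Kempa and T.~Kociumaka. Resolution of the Burrows--Wheeler transform conjecture. In \emph{FOCS}, 2020.
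\bibitem[KK23]{KK23} D.~Kempa and T.~Kociumaka. Collapsing the hierarchy of compressed data structures: Suffix arrays in optimal compressed space. In \emph{FOCS}, 2023. arXiv:2308.03635.
\bibitem[KK26]{KK26} D.~Kempa and T.~Kociumaka. Tight lower bounds for central string queries in compressed space. In \emph{SODA}, 2026.
\bibitem[KK26a]{KK26a} D.~Kempa and T.~Kociumaka. Cell-probe lower bounds and complexity-preserving reductions for suffix array queries. arXiv:2608.19172, 2026.
\bibitem[KK26b]{KK26b} D.~Kempa and T.~Kociumaka. Constant-time inverse suffix array queries in compact space and sublinear-time construction of suffix array indexes. arXiv:2608.19123, 2026.
\bibitem[KNP23]{KNP23} T.~Kociumaka, G.~Navarro, and N.~Prezza. Toward a definitive compressibility measure for repetitive sequences. \emph{IEEE Trans. Inf. Theory}, 2023.
\bibitem[Lar12]{Lar12} K.~G. Larsen. Higher cell probe lower bounds for evaluating polynomials. In \emph{FOCS}, 2012.
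\bibitem[P\u{a}t11]{Pat11} M.~P\u{a}tra\c{s}cu. Unifying the landscape of cell-probe lower bounds. \emph{SIAM J. Comput.}, 2011.
\bibitem[PTW10]{PTW10} R.~Panigrahy, K.~Talwar, and U.~Wieder. Lower bounds on near neighbor search via metric expansion. In \emph{FOCS}, 2010.
\bibitem[Rud59]{Rud59} W.~Rudin. Some theorems on Fourier coefficients. \emph{Proc. Amer. Math. Soc.}, 1959.
\bibitem[Sie04]{Sie04} A.~Siegel. On universal classes of extremely random constant-time hash functions. \emph{SIAM J. Comput.}, 2004.
\bibitem[SWA03]{SWA03} S.~Schleimer, D.~S. Wilkerson, and A.~Aiken. Winnowing: Local algorithms for document fingerprinting. In \emph{SIGMOD}, 2003.
\bibitem[Tha26]{Tha26} S.~V. Thankachan. Compressed inverse suffix arrays. arXiv:2607.17287, 2026.
\bibitem[VY13]{VY13} E.~Verbin and W.~Yu. Data structure lower bounds on random access to grammar-compressed strings. In \emph{CPM}, 2013.
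\end{thebibliography}

\end{document}
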